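\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rem}{\medskip\noindent{\bf Remark. }}

\begin{document}

\title{Smooth Non-Analytic Invariant Circles of the Standard Map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The invariant circles that KAM theory provides for the standard map are analytic. Circles with prescribed irregularities have been obtained by building a twist map around the circle \cite{H,Ar,AF,W}. Here the map is given in advance.

Part~1 shows that, for every nonzero parameter at which it has one KAM circle, the standard map has invariant circles which are $C^\infty$ and nowhere analytic.

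Part~2 shows that, for the same parameters, the conjugacy to the rotation takes every exact regularity $C^r$, $0\le r<\infty$, and can be singular. All this holds for any analytic twist map which has a KAM circle and no invariant circle of periodic points.
\end{abstract}

\maketitle

Notations: $\T=\R/\Z$, $S_\sigma=\{|\operatorname{Im}\theta|<\sigma\}$, and $|w|_\sigma$ is the supremum of $|w|$ on $S_\sigma$. Functions on strips are holomorphic, real on $\R$ and $1$-periodic, except for \emph{lifts} $u$, for which $u-\id$ is $1$-periodic. For non-integer $r$, $C^r$ is the H\"older space. When a frequency $\omega$ is understood,
\[w^\pm=w(\cdot\pm\omega),\qquad \Delta w=w^+-w,\qquad \nabla w=w-w^-.\]

An \emph{analytic twist map} is an analytic diffeomorphism $f:(x,y)\mapsto(x',y')$ between open subsets of $\T\times\R$, given by
\[y=-h_1(x,x'),\qquad y'=h_2(x,x').\]
Subscripts denote partial derivatives. The function $h$ is real analytic on an open subset of $\R^2$, is invariant under translation by $(1,1)$, and satisfies $h_{12}<0$. The \emph{standard map} with parameter $k$ is
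\[y'=y+\tfrac{k}{2\pi}\sin 2\pi x,\qquad x'=x+y'.\]

An \emph{invariant circle} is an invariant graph $y=\gamma(x)$ with $\gamma$ continuous. We write $g$ for the lift of the circle map induced on it. A \emph{hull function} of frequency $\omega$ is a continuous, strictly increasing lift $u$ with $g\circ u=u^+$. Hull functions are exactly the continuous, strictly increasing lifts which solve
\[E_\omega(u):=h_1(u,u^+)+h_2(u^-,u)=0,\]
the circle being recovered from $\gamma\circ u=-h_1(u,u^+)$. A \emph{KAM circle} is one for which $\omega$ is Diophantine and $u$ is an analytic diffeomorphism. We regard a circle with a hull function as a triple $\Gamma=(\omega,u,\gamma)$, and put
\[d(\Gamma,\tilde\Gamma)=|\omega-\tilde\omega|+\|u-\tilde u\|_{C^0}+\|\gamma-\tilde\gamma\|_{C^1}.\]

Throughout, $f$ is an analytic twist map such that
\[(\mathcal P)\qquad\text{no invariant circle of $f$ consists of periodic points.}\]
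We check at the end that the standard map satisfies $(\mathcal P)$ for all $k\neq0$. Some hypothesis is needed, as the case $k=0$ shows.

\medskip

Reminder: a $C^\infty$ invariant circle of $f$ with Diophantine rotation number is a KAM circle, by \cite{Y} and \cite{GL}. The circles at the threshold of break-up are not smooth, and their exponents are known numerically \cite{OP}. If the map may be chosen, irregular hull functions are easy to get, since any analytic circle diffeomorphism is the dynamics on an invariant circle of some analytic twist map \cite{H}. The non-differentiable circles of \cite{Ar,AF,W} belong to specially built maps which are not analytic. To our knowledge, it was not known whether the standard map has a $C^\infty$ circle which is not analytic, nor which regularities its hull functions can have.

\medskip

We use three tools. For a lift $u$, let $a=-h_{12}(u,u^+)\,u'\,(u')^+$. Direct computation gives
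\begin{gather}
u'E_\omega(u)=\big(h(u,u^+)\big)'-\Delta\big(h_2(u^-,u)u'\big),\quad\text{hence}\quad\int_\T u'E_\omega(u)=0,\label{mean}\\
u'\cdot DE_\omega(u)[u'w]=-\nabla(a\Delta w)+u'\,E_\omega(u)'\,w.\label{lin}
\end{gather}

\begin{lemma}[KAM theorem, after Levi and Moser \cite{LM}]\label{kam}
Let $K\subset\C^2$ be compact modulo $(1,1)$, with $h$ holomorphic and $h_{12}\ne0$ near $K$. There is a constant $C$ with the following property. Let $B\ge2$, let $\sigma\in[1/B,1]$, and assume $\dist(j\omega,\Z)\ge1/(Bj^2)$ for all $j\ge1$. Let $u$ be a lift with $(u,u^+)\in K$ and $1/B\le|u'|\le B$ on $S_\sigma$. If $\mu:=\sup_\R|E_\omega(u)|\le B^{-C}$, then there is a KAM circle of frequency $\omega$ whose hull function satisfies $|\tilde u-u|_{\sigma/4}\le B^C\sqrt\mu$.
\end{lemma}

\begin{proof}
We recall the argument because the dependence on $B$ matters. By the three lines theorem, $|E_\omega(u)|_{\sigma/2}=O(\sqrt\mu)$. By \eqref{mean} we can solve $\nabla z=u'E_\omega(u)$. Since $\int1/a\ge B^{-2}/\sup_K|h_{12}|$, we can add a constant to $z$ so that $\int z/a=0$, and then solve $\Delta w=z/a$. Each inversion costs a factor $O(B\eta^{-3})$ for a loss of width $\eta$. By \eqref{lin},
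\[E_\omega(u+u'w)=E_\omega(u)'\,w+O(|u'w|^2).\]
So an error $\mu_j$ gives a correction at most $(B/\eta)^{C_0}\mu_j$ and a new error at most $(B/\eta)^{C_0}\mu_j^2$, where $C_0=C_0(h,K)$. With losses $\eta_j=2^{-j}\sigma/10$, the iteration converges if $C$ is large enough.
\end{proof}

\begin{lemma}[Neishtadt \cite{N}; Gelfreich, Vieiro \cite{GV}]\label{aver}
For each $R\geq2$ there is a constant $C$ with the following property. Let $\sigma\le1$. Let $F$ be a real holomorphic exact symplectic map on $S_\sigma\times\{|Y|<R\}$, commuting with $\theta\mapsto\theta+1$, with $|F-\id|\le\mu\le\sigma/C$. Then there is a real holomorphic function $G$ on $S_{\sigma/2}\times\{|Y|<R-1\}$, $1$-periodic in $\theta$, such that, where defined,
\[\big|(G_Y,-G_\theta)-(F-\id)\big|\le C(\mu/\sigma)^2,\qquad|G\circ F-G|\le Ce^{-\sigma/(C\mu)}.\]
\end{lemma}

\rem Theorem 5.1 of \cite{GV} gives a vector field $X=F-\id+O(\mu^2/\sigma)$ which is exponentially close to a Hamiltonian field, and whose time one map is exponentially close to $F$. It is a linear combination of the $F^j-\id$, so it is real and periodic. Its divergence is exponentially small. So is its flux $\kappa=\int_\T X^Y(\theta,0)\,d\theta$, because $F$ is exact. One takes
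\[G(\theta,Y)=\int_0^YX^\theta(\theta,\cdot)-\int_0^\theta\big(X^Y(\cdot,0)-\kappa\big).\]

The third tool follows at once from the decay of Fourier coefficients.

\begin{lemma}\label{per}
If $w$ is $1/q$-periodic on $S_\sigma$, has a real zero, and $q\sigma\ge1$, then $|w|_{\sigma/2}\le5e^{-\pi\sigma q}|w|_\sigma$.
\end{lemma}

\part{Smooth circles which are nowhere analytic}

Fix a KAM circle $\Gamma=(\alpha,u,\gamma)$, and let $p/q$ run through the convergents of $\alpha$. Limits are taken as $q\to\infty$, and statements are meant for $q$ large. The letter $C$ stands for constants independent of $q$. Let $\Pi w=\frac1q\sum_{j=0}^{q-1}w(\cdot+j/q)$.

We first attach a potential $V$ to the resonance $p/q$. Exponentially small upper bounds for such quantities are known, see for instance \cite{MRT}. We will need no lower bound for $V$ and no information on its shape, only that $V\not\equiv0$.

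\begin{lemma}\label{pot}
There are $\delta\in(0,1)$ and lifts $U=U_q$, tending to $u$ uniformly on $S_{2\delta}$, with the following properties. The function $W=U'E_{p/q}(U)$ satisfies $|W|\le2|\Pi W|$ at each point of $S_\delta$. The primitive $V$ of $\Pi W$ with $\min_\R V=0$ is $1/q$-periodic, is not identically zero, and satisfies $|V|_\delta\le e^{-q/C}$.
\end{lemma}

\begin{proof}
Suppose $u_\beta$ is a polynomial in $\beta$ with $u_0=u$ and $E_{\alpha+\beta}(u_\beta)=\beta^jF+O(\beta^{j+1})$, where $j\geq 1$. Then $\int u'F=0$ by \eqref{mean}. As $\alpha$ is Diophantine, we can solve $\nabla(a\Delta w)=u'F$ for the data $(\alpha,u)$. By \eqref{lin}, adding $\beta^ju'w$ to $u_\beta$ removes $F$. Do this for $j=1,2$, and take $\beta=p/q-\alpha=O(q^{-2})$. We get lifts $u_*\to u$ with $E_{p/q}(u_*)=O(q^{-6})$ on a fixed strip $S_{4\delta}$.

From here on the frequency is $p/q$, and $a$ is attached to $u_*$. We take $\delta$ so small that, on $S_{4\delta}$, $u_*'$ and $a$ stay in a fixed compact subset of the right half-plane. We use the norm $|\cdot|_{3\delta}$.

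On $\ker\Pi$, the operator $\Delta$ has the inverse $F\mapsto\frac1q\sum_{j=0}^{q-1}jF(\cdot+jp/q)$, of norm at most $q$. The same bound holds for $\nabla^{-1}$. Hence $w\mapsto\nabla(a\Delta w)$ has a right inverse $P$ on $\ker\Pi$, of norm $O(q^2)$:
\[PF=\Delta^{-1}\Big(\frac1a\Big(z-\frac{\Pi(z/a)}{\Pi(1/a)}\Big)\Big),\qquad z=\nabla^{-1}F.\]
Let $N(w)=u_*'E_{p/q}(u_*+u_*'w)+\nabla(a\Delta w)$. Then $N(0)=O(q^{-6})$. By \eqref{lin}, $N$ is $O(q^{-3})$-Lipschitz on the ball of radius $q^{-3}$. So $P(1-\Pi)N$ is a contraction of this ball. Let $w$ be its fixed point and $U=u_*+u_*'w$.

The function $\lambda=u_*'E_{p/q}(U)=\Pi N(w)$ is $1/q$-periodic. We have $W=\lambda\nu$ and $\Pi W=\lambda\,\Pi\nu$, where $\nu=U'/u_*'\to1$ on $S_{2\delta}$. This gives $|W|\le2|\Pi W|$. By \eqref{mean}, $\Pi W$ has mean zero, so $V$ is $1/q$-periodic, and lemma~\ref{per} gives the bound on $V$. If $V\equiv0$ then $W\equiv0$, so $U$ is a hull function of frequency $p/q$. This contradicts $(\mathcal P)$.
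\end{proof}

From now on $a$ is attached to $(p/q,U)$, and
\[b=\Pi(1/a),\qquad m=h_2(U^-,U)\,U'.\]
Uniformly on $S_\delta$, $b$ tends to a constant $b_\infty>0$ and $m$ tends to $(\gamma\circ u)\,u'$.

\begin{definition}
A \emph{scale} is a pair of sequences $\eps=\eps_q>0$ and $\sigma=\sigma_q\in(0,\delta]$ such that $|V|_\sigma\le\eps^2$ and $\eps\,(q/\sigma)^N\to0$ for every $N$. Given a scale, we put $s=V/\eps^2$, and we write $O^*(X)$ for $O\big((q/\sigma)^CX\big)$.
\end{definition}

Given a scale, we use the coordinates $(\theta,Y)$ defined by
\[x=U(\theta),\qquad y=\big(m(\theta)+\eps Y\big)/U'(\theta).\]
Fix $R\geq 2$ with $b_\infty R^2\ge100$.

\begin{lemma}\label{int}
There is a real holomorphic function $H$ on $S_{\sigma/10}\times\{|Y|<R\}$, $1$-periodic in $\theta$, such that
\[H=\tfrac12bY^2-s+O^*(\eps),\qquad|H\circ f-H|\le\exp(-\eps^{-1/2}).\]
\end{lemma}

\begin{proof}
Let $(\theta_1,Y_1)=f(\theta,Y)$, write $\theta_1=\theta+p/q+v$, and put
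\[L(\theta,v)=h\big(U(\theta),U(\theta_1)\big)-\int_\theta^{\theta_1}m.\]
This function is periodic in $\theta$ and generates $f$:
\[\eps Y=L_v-L_\theta,\qquad\eps Y_1=L_v.\]
In particular $f$ is exact in the new coordinates. At $v=0$ one finds $L_\theta=W$, $L_v=0$ and $L_{vv}=a$. Moreover $L$ is uniformly bounded for $\theta\in S_{3\delta/4}$ and $v$ in a fixed disk. By lemma~\ref{pot}, $W=O^*(\eps^2)$ on $S_{\sigma/2}$. For $\theta\in S_{\sigma/2}$ and bounded $Y$, we therefore get
\begin{equation}\label{map}
\theta_1=\theta+\frac pq+\frac{\eps Y}{a}+O^*(\eps^2),\qquad
Y_1=Y+\frac W\eps-\frac\eps2\Big(\frac1a\Big)'Y^2+O^*(\eps^2).
\end{equation}
Hence $f^j(\theta,Y)=(\theta+jp/q,Y)+O^*(\eps)$ for $j\le q$ on $S_{\sigma/4}\times\{|Y|<R+2\}$. Summing \eqref{map} along the orbit gives
\[f^q-(p,0)=\id+q\eps\,\big(bY,\ s'-\tfrac12b'Y^2\big)+O^*(\eps^2).\]
Lemma~\ref{aver} gives a function $G$ with $|G\circ f^q-G|\le\exp(-\eps^{-2/3})$ and, after adding a constant, $G=q\eps(\frac12bY^2-s)+O^*(\eps^2)$. Since $b$ and $s$ are $1/q$-periodic, we may take $H=\frac1{q^2\eps}\sum_{j=0}^{q-1}G\circ f^j$.
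\end{proof}

We now describe the level curves of $H$. For each $\theta$, the function $H(\theta,\cdot)$ has a single critical point $Y_{\rm cr}(\theta)=O^*(\eps)$ in $|Y|<R/2$. There,
\[H=\tfrac12\zeta^2-\hat s(\theta),\qquad\zeta=(Y-Y_{\rm cr})\sqrt{b+O^*(\eps)},\qquad\hat s=s+O^*(\eps).\]
Adding a constant $O^*(\eps)$ to $H$, we arrange that $\min_\R\hat s=0$. Put
\[B=\exp(\eps^{-1/4}).\]
For $c\in[1/(2B),5]$, let $Y=Y_c(\theta)$ be the curve $\zeta=\sqrt{2(c+\hat s)}$, and let $v_c=H_Y(\cdot,Y_c)$. By Cauchy's estimate, $|\hat s(\theta)-\hat s(\operatorname{Re}\theta)|\le c/10$ on $S_{c\sigma/C}$. On this strip, $Y_c$ and $v_c$ are holomorphic and
\begin{equation}\label{level}
Y_c=\sqrt{2(c+\hat s)/b}+O^*(\eps),\qquad v_c=\big(1+O^*(\eps)\big)\sqrt{2b(c+\hat s)}.
\end{equation}
On $\R$ we have $\hat s'^2\le2\hat s\sup|\hat s''|$, because $\hat s\ge0$. Thus $Y_c'=O^*(1)$ on $\R$, uniformly in $c$.

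Let $T_c=\int_0^1d\theta/v_c$, and define the lift $\varphi_c$ by
\[\varphi_c^{-1}(\theta)=\frac1{T_c}\int_0^\theta\frac{d\theta}{v_c}.\]
We have $1/C\le T_c\le C/\sqrt c$, and $\operatorname{Re}(\varphi_c^{-1})'\ge\sqrt c/C$ on $S_{c\sigma/C}$. So $\varphi_c$ is holomorphic on a strip $S_{c^2\sigma/C}$, where $\sqrt c/C\le|\varphi_c'|\le C/\sqrt c$.

\begin{lemma}\label{circ}
Fix a scale and an integer $n\ge1$. For each $c\in[1/B,3]$ there is a KAM circle $\Gamma_c=(\omega_c,u_c,\gamma_c)$ such that the three quantities
\[|u_c-U\circ\varphi_c|_{c^2\sigma/C},\qquad\|u_c-U\circ\varphi_c\|_{C^n},\qquad\big\|\gamma_c\circ U-(m+\eps Y_c)/U'\big\|_{C^n}\]
are at most $1/B$. For any choice of $c=c_q$, we have $d(\Gamma_c,\Gamma)\to0$. If $1/c=O^*(1)$, then also $\|\gamma_c-\gamma\|_{C^n}\to0$.
\end{lemma}

\begin{proof}
Call a function on a real domain \emph{moderate} if it and each of its derivatives are bounded by some power of $B$. Call it \emph{negligible} if they are $O(B^{-N})$ for all $N$.

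The formulas $\theta=\varphi_c(t)$, $Y=Y_c(\theta)$ define coordinates $(t,c)$ on the real annulus $\{\zeta>0,\ 1/(2B)\le H\le5\}$. Since $c+\hat s\ge1/(2B)$, this change of coordinates and its inverse are moderate. We have $d\theta\wedge dY=T_c\,dt\wedge dc$.

The image under $f$ of the part $1/B\le c\le4$ is connected. It avoids $\{\zeta=0\}$, where $H\le0$, and it meets $\{\zeta>0\}$ by \eqref{map}. So it lies in our annulus. Write $f(t,c)=(t_1,c_1)$. By lemma~\ref{int}, $c_1-c$ is negligible. Since $f$ preserves area, $\partial t_1/\partial t-1$ is negligible too. Thus, up to negligible terms,
\[f(t,c)=(t+\omega(c),c),\qquad\text{where }\omega(c):=t_1(0,c).\]
Consequently $E_{\omega(c)}(U\circ\varphi_c)$ is negligible. By \eqref{map}, $\varphi_c(t+\omega(c))-\varphi_c(t)=p/q+O(\eps)$. Integrating in $t$ gives $\omega(c)=p/q+O(\eps)$.

Next we bound $\omega'$ from below. Let $\tau=-\partial_c\varphi_c/\varphi_c'$, which is periodic in $t$. Up to a negligible term, the chain rule gives
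\[\frac{\partial\theta_1}{\partial Y}=v_c(\theta)\,\varphi_c'(t_1)\,\big(\omega'(c)+\tau(t)-\tau(t+\omega(c))\big).\]
The left side is at least $\eps/C$ by \eqref{map}. Dividing by the first two factors, which are positive and moderate, and integrating in $t$, we get $\omega'(c)\ge B^{-C}$.

Fix $N$. The image of $[c,c+B^{-N}]$ under $\omega$ has length at least $4\kappa$, where $\kappa=B^{-N-C}/4$. In a unit interval, the numbers $\omega$ with $\dist(j\omega,\Z)<\kappa/j^2$ for some $j\geq1$ have measure at most $\sum2\kappa/j^2<4\kappa$. So there is $\tilde c\in[c,c+B^{-N}]$ for which $\omega_c:=\omega(\tilde c)$ is not one of them.

Apply lemma~\ref{kam} to $U\circ\varphi_{\tilde c}$ on $S_{c^2\sigma/C}$, with a power of $B$ in place of $B$, and with $K$ a small fixed neighborhood of $\{(x,g(x)):x\in\R\}$. The correction is $O(B^{-N'})$ for all $N'$. So the three estimates hold with negligible errors if $\varphi_c,Y_c$ are replaced by $\varphi_{\tilde c},Y_{\tilde c}$. In the norms of the statement, the derivatives of $\varphi_c$ and $Y_c$ with respect to $c$ are bounded by a power of $B$ independent of $N$. Taking $N$ large proves the three estimates.

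As $\eps Y_c\to0$ in $C^1$, we get $\gamma_c\to\gamma$ in $C^1$. If $1/c=O^*(1)$, then \eqref{level} and Cauchy's estimate give convergence in $C^n$. Finally $\omega_c\to\alpha$, $u_c(0)\to u(0)$, and the circle maps $g_c$ tend uniformly to $g$. Hence $u_c(j\omega_c)=g_c^j(u_c(0))\to u(j\alpha)$ for each $j$. The $u_c$ are increasing and the points $j\alpha$ are dense modulo $1$, so $u_c\to u$ uniformly.
\end{proof}

Let $\mathcal A_n$ be the set of functions on $\T$ which extend to $S_{1/n}$ with modulus at most $n$. It is closed in $C^0$, by Montel's theorem. Every analytic function belongs to some $\mathcal A_n$.

\begin{lemma}[perturbation]\label{pert1}
For every KAM circle $\Gamma=(\alpha,u,\gamma)$ and every $n$, there is a sequence of KAM circles $(\tilde\omega,\tilde u,\tilde\gamma)$ such that
\begin{enumerate}
\item $\tilde\omega\to\alpha$,
\item $\tilde u\to u$ and $\tilde\gamma\to\gamma$ uniformly on some fixed strip,
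\item $\tilde\gamma\notin\mathcal A_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\eta\in(0,\delta]$ with $U(S_\eta)\subset S_{1/n}$ for all large $q$. Take $\sigma=\eta/28$ and $\eps^2=|V|_\sigma$. By lemma~\ref{pot} this is a scale, and $|s|_\sigma=1$. Consider the circles $\Gamma_c$ of lemma~\ref{circ} for $c=1,2,3$.

The functions $u_c-u$ are bounded on a fixed strip and tend to $0$ on $\R$, hence on a smaller strip. The same follows for $\gamma_c-\gamma$, since $\gamma_c=-h_1(u_c,u_c^+)\circ u_c^{-1}$. So it is enough to show that, for $q$ large, one of $\gamma_1,\gamma_2,\gamma_3$ is not in $\mathcal A_n$.

Assume that all three are in $\mathcal A_n$ for infinitely many $q$, and keep only those $q$. The functions
\[y_c=\sqrt{b/2}\;\big(U'\cdot\gamma_c\circ U-m\big)\]
are then uniformly bounded on $S_\eta$. On $\R$, lemma~\ref{circ} and \eqref{level} give $y_c=\eps\sqrt{c+s}+O^*(\eps^2)$. Thus $y_c^2-c\,\eps^2-V$ is $O(1)$ on $S_\eta$ and $O(\eps^{14/5})$ on $\R$. By the three lines theorem it is $O(\eps^{12/5})$ on $S_{\eta/7}$. With $z_c=y_c/\eps$, this reads
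\[z_c^2=c+s+o(1)\quad\text{uniformly on }S_{\eta/7},\qquad c=1,2,3.\]
So $z_1^2,z_2^2,z_3^2$ are pairwise distinct at each point of $S_{\eta/7}$, and the two functions
\[w_\pm=\frac{z_2-z_1}{\pm z_3-z_1}\]
omit $0$, $1$ and $\infty$ there. At a real zero of $s$, they tend to $(\sqrt2-1)/(\pm\sqrt3-1)$. They are periodic, and the hyperbolic metric of $\C\setminus\{0,1\}$ is complete. By the Schwarz--Pick lemma, $w_\pm(S_{\eta/14})$ lies in a compact subset of $\C\setminus\{0,1\}$ independent of $q$.

It follows that $|s|_{\eta/14}$ is bounded. Otherwise $s\to\infty$ at some points of $S_{\eta/14}$, along a subsequence. Passing to a further subsequence, $z_2/z_1$ and $z_3/z_1$ have limits in $\{1,-1\}$ at these points. Choose the sign so that $\pm z_3/z_1\to-1$. Then $w_\pm$ tends to $0$ or to $1$, which is impossible.

Since $s$ is $1/q$-periodic and has a real zero, lemma~\ref{per} now gives $|s|_{\eta/28}\to0$. This contradicts $|s|_\sigma=1$.
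\end{proof}

We pass to the limit by converging in one space while escaping a sequence of compact sets. This scheme was used for Siegel disks by Avila, Buff and Ch\'eritat \cite{ABC,BC}.

\begin{lemma}\label{lim}
Suppose KAM circles $\Gamma^0,\Gamma^1,\dots$ are chosen one after the other, and that $d(\Gamma^n,\Gamma^{n-1})$ can be taken as small as we wish. Once $\Gamma^n$ is chosen, let $\mathcal U_n$ be any $d$-neighborhood of it in the space of all triples. Then we can make the sequence converge to an invariant circle $(\omega,u,\gamma)\in\bigcap\mathcal U_n$, where $\omega$ is irrational, $u$ is a hull function, and $g$ is a $C^1$ diffeomorphism. If $\gamma$ lies in no $\mathcal A_n$, it is nowhere analytic.
\end{lemma}

\begin{proof}
Choose nested closed balls, the $n$-th being centered at $\Gamma^n$, contained in $\mathcal U_n$, and of radius at most $2^{-n}$. Take the first so small that its graphs stay in a compact part of the domain of $f$ and have $g'>0$. For $n\geq1$, take the $n$-th so small that $n\omega\notin\Z$ and $\min\big(u(\cdot+1/n)-u\big)>0$ on it.

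The limit lies in all the balls. So $\omega$ is irrational, and $u$ is nondecreasing and constant on no interval. The relations $E_\omega(u)=0$ and $\gamma\circ u=-h_1(u,u^+)$ pass to the limit. The set of points near which $\gamma$ is analytic is open and invariant under $g$, and $g$ is minimal. So this set is empty or equal to $\T$.
\end{proof}

\begin{theorem}\label{thm1}
Let $f$ be an analytic twist map satisfying $(\mathcal P)$, and let $\Gamma^0=(\omega^0,u^0,\gamma^0)$ be a KAM circle. Let $\eta>0$, and let $(M_j)_{j\geq0}$ be positive numbers with $M_j^{1/j}\to1$. Then $f$ has an invariant circle $(\omega,u,\gamma)$ such that
\begin{enumerate}
\item $\omega$ is irrational and $|\omega-\omega^0|<\eta$,
\item $\sum_{j\in\Z}M_{|j|}\big(|\widehat{(u-u^0)}(j)|+|\widehat{(\gamma-\gamma^0)}(j)|\big)<\eta$,
\item $\gamma$ is $C^\infty$ and $u$ is a $C^\infty$ diffeomorphism,
\item $\gamma$ is nowhere analytic.
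\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that $M_j\ge e^{\sqrt j}$ and that $\eta$ is small. Then (2) implies (3).

Uniform convergence on a strip implies convergence for the norm in (2). So lemma~\ref{pert1}, applied to $\Gamma^{n-1}$, gives KAM circles $\Gamma^n$ with $\gamma^n\notin\mathcal A_n$, arbitrarily $d$-close to $\Gamma^{n-1}$, and within $2^{-n-1}\eta$ of it for that norm. Apply lemma~\ref{lim} with $\mathcal U_0=\{|\omega-\omega^0|<\eta\}$ and $\mathcal U_n=\{\gamma\notin\mathcal A_n\}$ for $n\geq1$.
\end{proof}

With $M_j=\exp\big(j/\log(j+2)\big)$, the circle belongs to every Gevrey class of order greater than $1$. By the reminder above, $\omega$ is necessarily a Liouville number.

\part{Hull functions with prescribed regularity}

Fix $r\ge0$ and a KAM circle $\Gamma=(\alpha,u,\gamma)$, and keep the notations of Part~1. We now adapt the scale to the size of $V$ on the real line:
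\[\max_\R V=e^{-\ell},\qquad A=r+4,\qquad\sigma=1/\ell,\qquad\eps^2=\ell^Ae^{-\ell}.\]
By lemma~\ref{pot}, $\ell\ge q/C$. The three lines theorem gives
\begin{equation}\label{growth}
|V(\theta)|\le\exp\big(-\ell+\ell\,|\operatorname{Im}\theta|/\delta\big)\quad\text{on }S_\delta.
\end{equation}
So $(\eps,\sigma)$ is a scale, the symbol $O^*$ hides only powers of $\ell$, and
\[\max_\R s=\ell^{-A},\qquad|s|_\sigma\le C\ell^{-A}.\]

\begin{lemma}\label{ends}
As $q\to\infty$:
\begin{itemize}
\item[a)] for $c=1$, $\|\varphi_c-\id\|_{C^r}\to0$;
\item[b)] for $c=\ell^{-A}$, eventually $\sup|\varphi_c'-1|>1/10$;
\item[c)] for $c=1/B$, eventually $T_c\ge\eps^{-1/5}$, and $\|\varphi_c-\id\|_{C^\rho}\to\infty$ for all $\rho\in(0,1)$.
\end{itemize}
\end{lemma}

\begin{proof}
a) By \eqref{level}, $v_1=\sqrt{2b}\,(1+O(\ell^{-A}))$ on $S_{\sigma/C}$. By Cauchy's estimate, $v_1$ tends to the constant $\sqrt{2b_\infty}$ in $C^j$ for all integers $j\le r+2$.

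b) Here $v_c=(1+o(1))\sqrt{2b_\infty(c+s)}$ on $\R$, and $s(\R)=[0,c]$. So $\max\varphi_c'/\min\varphi_c'$ tends to $\sqrt2>11/9$.

c) If $\theta_0$ is a real zero of $\hat s$, then $\hat s(\theta)\le C\ell^2(\theta-\theta_0)^2$ on $\R$. Hence
\[T_c\ge\frac1C\int_0^1\frac{d\theta}{\sqrt{c+\ell^2\theta^2}}\ge\frac{\log B}{C\ell}\ge\eps^{-1/5}.\]
Around a maximum of $s$ there is an interval $I$ of length $1/(C\ell)$ on which $\hat s\ge\ell^{-A}/2$. So $\varphi_c^{-1}(I)$ has length $O^*(\eps^{1/5})$, and $|I|/|\varphi_c^{-1}(I)|^\rho\to\infty$.
\end{proof}

\begin{lemma}[perturbation]\label{pert2}
Let $\Gamma=(\alpha,u,\gamma)$ be a KAM circle, $0\le r<r'$, $\eta>0$ and $n\ge1$. There is a KAM circle $\tilde\Gamma=(\tilde\omega,\tilde u,\tilde\gamma)$ such that
\begin{enumerate}
\item $d(\tilde\Gamma,\Gamma)<\eta$,
\item $\|\tilde u-u\|_{C^r}<\eta$,
\item $\|\tilde u-\id\|_{C^{r'}}>n$,
\item if $r\ge1$, then $\|\tilde\gamma-\gamma\|_{C^n}<\eta$.
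\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $n\ge r'$. We take $\tilde\Gamma=\Gamma_c$ from lemma~\ref{circ}, with $q$ large and $c=c_q$ chosen below. Condition (1) holds for any choice. Note also that if $u_c-\id$ is bounded in $C^{r'}$ along a subsequence, then so is $U\circ\varphi_c-\id$, and so is $\varphi_c-\id$.

If $r=0$, take $c=1/B$. Then (2) follows from (1), and (3) follows from lemma~\ref{ends}~c).

If $r>0$, fix $\eta_1\in(0,1/10)$. The norm $\|\varphi_c-\id\|_{C^r}$ depends continuously on $c$. By lemma~\ref{ends} and the intermediate value theorem, there is $c$ with
\[\|\varphi_c-\id\|_{C^r}=\eta_1.\]
We can take $c\in[1/B,1]$ if $r<1$, and $c\in[\ell^{-A},1]$ if $r\ge1$. In the latter case $1/c=O^*(1)$, which gives (4).

The lifts $U$ converge to $u$ in $C^\infty$, so $\|u_c-u\|_{C^r}\le C\eta_1+o(1)$ with $C$ independent of $\eta_1$. This gives (2) for $\eta_1$ small. Finally $\varphi_c\to\id$ uniformly, because $u_c\to u$ uniformly. If $\varphi_c-\id$ were bounded in $C^{r'}$ along a subsequence, it would tend to $0$ in $C^r$ along that subsequence, contrary to the choice of $c$. This gives (3).
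\end{proof}

\begin{theorem}\label{thm2}
Let $f$ and $\Gamma^0$ be as in theorem~\ref{thm1}. For all $r\in[0,\infty)$ and $\eta>0$, $f$ has an invariant circle $\Gamma=(\omega,u,\gamma)$ such that
\begin{enumerate}
\item $\omega$ is irrational and $d(\Gamma,\Gamma^0)<\eta$,
\item the hull function $u$ is $C^r$,
\item there is no interval and no $r'>r$ such that $u$ is $C^{r'}$ on that interval,
\item $\gamma$ is $C^1$ and nowhere analytic, and it is $C^\infty$ if $r\ge1$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose non-integers $r_n$ decreasing to $r$. The sets $K_n=\{u:\|u-\id\|_{C^{r_n}}\le n\}$ are closed in $C^0$.

At step $2n-1$, use lemma~\ref{pert1} to get $\gamma^{2n-1}\notin\mathcal A_n$. At step $2n$, use lemma~\ref{pert2} to get $u^{2n}\notin K_n$. In both steps we move the hull function by less than $2^{-n}$ in $C^r$ and, if $r\ge1$, the graph by less than $2^{-n}$ in $C^n$. Apply lemma~\ref{lim}, with $\mathcal U_0$ the ball of radius $\eta$ about $\Gamma^0$, $\mathcal U_{2n-1}=\{\gamma\notin\mathcal A_n\}$ and $\mathcal U_{2n}=\{u\notin K_n\}$. The limit satisfies (1), (2) and (4), and $u$ lies in no $K_n$.

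Suppose $u$ is $C^{r'}$ on an open interval $I$, with $r'>r$. If $r<1$, we may assume $r'<1$. In all cases the identity $u(\cdot+j\omega)=g^j\circ u$ shows that $u$ is $C^{r'}$ on each $I+j\omega$. Finitely many of these intervals cover $\T$. So $u\in K_n$ for $n$ large, a contradiction.
\end{proof}

\medskip
\noindent\textsl{\large Variation}
\medskip

For $r=0$ the conclusion can be strengthened.

\begin{theorem}\label{thm3}
In theorem~\ref{thm2} with $r=0$, one can also require that $u'=0$ almost everywhere. The invariant probability measure of the circle is then singular with respect to arc length.
\end{theorem}

\begin{proof}
Consider the circle used in lemma~\ref{pert2} for $r=0$, so that $c=1/B$. The set $Z=\{\theta\in\T:s(\theta)<\eps^{1/4}\}$ is a finite union of intervals.

We claim that its length $|Z|$ tends to $0$. On the disk of radius $6/q$ about a real maximum of $V$, the function $e^\ell V$ equals $1$ at the center and is bounded by $e^{C\ell/q}$, by \eqref{growth}. Fix $\tau>0$. Cartan's minimum modulus estimate \cite[Chap.~I, Theorem~11]{L} gives $|e^\ell V|\ge e^{-C_\tau\ell/q}$ on the concentric disk of radius $1/q$, outside disks whose diameters add up to at most $\tau/q$. For $q$ large, $\ell^{-A}e^{-C_\tau\ell/q}>\eps^{1/4}$. As $V$ is $1/q$-periodic, $|Z|\le\tau$. This proves the claim.

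Outside $Z$ we have $v_c\ge\eps^{1/8}/C$. Put $J=\varphi_c^{-1}(Z)$. By lemmas~\ref{ends}~c) and~\ref{circ},
\[1-|J|\le C\eps^{1/5-1/8}\to0,\qquad|u_c(J)|\le C|Z|+1/B\to0.\]
So at step $2n$ of the previous proof we can find a finite union of intervals $J_n$ with $|J_n|>1-1/n$ and $|u^{2n}(J_n)|<1/n$. The last inequality is an open condition on the values of the hull function at the endpoints of $J_n$, and we add it to $\mathcal U_{2n}$. The limit satisfies $\int_{J_n}u'\le|u(J_n)|<1/n$ for all $n$, hence $u'=0$ almost everywhere. The invariant measure of $g$ is the image of Lebesgue measure under $u$, so it is singular.
\end{proof}

\medskip
\noindent\textsl{Examples:}
\medskip

Let $F$ be a nonzero real trigonometric polynomial of mean zero. Then the map
\[y'=y+F(x),\qquad x'=x+y'\]
satisfies $(\mathcal P)$. Indeed, a circle of periodic points with rotation number $p/q$ would give uncountably many points of the analytic set
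\[X=\{x\in\C^q:\ x_{j+1}-2x_j+x_{j-1}=F(x_j)\text{ for all }j\},\qquad x_{j+q}:=x_j+p.\]
So $X$ would have an irreducible component $X_0$ of positive dimension. The equations give $e^{2\pi|\operatorname{Im}x_j|}\le C(1+|x|)$ on $X$. Hence $\exp(-\sum_{j=1}^q x_j^2)$ tends to $0$ at infinity in $X$. By the maximum principle, this function is a nonzero constant on $X_0$. So $X_0$ is compact, which is impossible in $\C^q$.

Theorems~\ref{thm1}, \ref{thm2} and~\ref{thm3} therefore apply near every KAM circle of the standard map, for every $k\ne0$. Such circles exist
\begin{itemize}
\item for all sufficiently small $k$, by lemma~\ref{kam};
\item for $k=0.9716$, by the computer assisted proof of \cite{FHL}. The last circle is believed to disappear at $k\approx0.971635$.
\end{itemize}

\rem All our circles are $C^1$, and in theorem~\ref{thm2} it is the regularity of $u$ that is prescribed. For $r<1$ we have not determined the exact regularity of $\gamma$. Mather's question, whether an analytic twist map can have an irrational invariant circle which is not $C^1$ (see \cite{W}), is not answered here.

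\end{document}
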